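\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{claims}{Claim}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
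\newcommand\C{\mathbb{C}}
\newcommand\I{\mathcal{I}}
\newcommand\K{\mathcal{K}}
\newcommand\B{\mathcal{B}}

\title{On the cohomological dimension of the Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\I_g(k)$ be the $k^{\text{th}}$ term of the Johnson filtration of the mapping class group of a closed surface of genus $g \geq 2$. We prove that $\I_g(k)$ has cohomological dimension $2g-3$ for all $k \geq 2$. This completes the solution of a problem of Farb, whose cases $k=1,2$ are due to Bestvina--Bux--Margalit. The same formula holds for the lower central and derived series of the Torelli group. We also prove that the top homology of each of these groups is not finitely generated, even as a module over the Torelli group. The proofs treat the homology of a normal subgroup as a module over the quotient and estimate its rank using the Birman exact sequence.
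\end{abstract}

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g \geq 2$, let $\pi$ be its fundamental group, and let $\Mod_g$ be its mapping class group. Write $\gamma_k(G)$ for the lower central series of a group $G$, starting with $\gamma_1(G)=G$. The {\em Johnson filtration}
\[\Mod_g \supset \I_g(1) \supset \I_g(2) \supset \I_g(3) \supset \cdots\]
is defined by letting $\I_g(k)$ be the kernel of the outer action of $\Mod_g$ on $\pi/\gamma_{k+1}(\pi)$. Its first two terms are the {\em Torelli group} $\I_g = \I_g(1)$ and the {\em Johnson kernel} $\K_g = \I_g(2)$. Johnson \cite{JohnsonII} showed that $\K_g$ is generated by Dehn twists about separating curves.

Farb \cite[Problem 5.9]{Farb} asked for the cohomological dimension of $\I_g(k)$ for all $k \geq 1$. Harer \cite{Harer} had computed the virtual cohomological dimension of $\Mod_g$, and Bestvina--Bux--Margalit \cite{BBM} went on to deal with $k=1$ and $k=2$. The answers are
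\begin{equation}\label{eqn:known}
\vcd(\Mod_g) = 4g-5, \qquad \cd(\I_g) = 3g-5, \qquad \cd(\K_g) = 2g-3.
\end{equation}
For $k \geq 3$, the best earlier estimate that we know of is
\[g-1 \leq \cd(\I_g(k)) \leq 2g-3.\]
The lower bound comes from free abelian subgroups (see \cite[\S 5]{Farb}), and the upper bound comes from \eqref{eqn:known}. They agree only when $g=2$.

\paragraph{The dimension of the Johnson filtration.}
The pattern in \eqref{eqn:known} might lead one to expect further drops in dimension. Our first theorem says that there are none.

\begin{maintheorem}[Dimension of the Johnson filtration]\label{main:johnson}
For all $g \geq 2$ and $k \geq 2$, we have $\cd(\I_g(k)) = 2g-3$.
\end{maintheorem}

\begin{remark}
For $k=2$, the lower bound is realized by the twists about $2g-3$ disjoint separating curves. These twists do not lie in $\I_g(3)$. The subgroups that we use instead are stabilizers of collections of $g$ nonseparating curves.
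\end{remark}

\paragraph{Other normal subgroups.}
Since $\gamma_k(\I_g) \subset \I_g(k)$, the quotient $\I_g/\I_g(k)$ is nilpotent. Our proof only needs it to be amenable, and it also allows a marked point. For $p \in \{0,1\}$, let $\Mod_{g,p}$ be the mapping class group of $\Sigma_g$ with $p$ marked points. Let $\I_{g,p}(k)$ be its Johnson filtration, with first terms $\I_{g,p}$ and $\K_{g,p}$. When $p=1$, these are defined using the action on $\pi$ rather than the outer action.

\begin{maintheorem}[Amenable quotients]\label{main:amenable}
Let $g \geq 2$ and $p \in \{0,1\}$. Let $N$ be a normal subgroup of $\Mod_{g,p}$ such that $N \subset \K_{g,p}$ and $\I_{g,p}/N$ is amenable. Then $\cd(N) = 2g-3+p$.
\end{maintheorem}

Theorem \ref{main:johnson} is a special case. Theorem \ref{main:amenable} also applies to every term of the lower central series and of the derived series of $\I_{g,p}$, from the commutator subgroup onward. In \S\ref{section:boundary} we deduce that on a surface with one boundary component, the $k^{\text{th}}$ term of the Johnson filtration has dimension $2g-2$ for $k \geq 3$.

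\begin{remark}
Some hypothesis on the quotient is necessary. By work of Dahmani--Guirardel--Osin \cite{DGO}, the normal closure of a suitable power of a pseudo-Anosov element of $\K_g$ is a free group.
\end{remark}

\paragraph{The top homology.}
Gaifullin \cite{GaifullinStable} recently proved that $\HH_j(\I_g;\Z)$ is finitely generated for $j \leq g-2$. In high degrees the situation is different. Bestvina--Bux--Margalit \cite{BBM} showed that the top homology of $\I_g$ is infinitely generated, and Gaifullin \cite{GaifullinTop} showed that $\HH_{2g-3}(\K_g;\Q)$ is not even finitely generated over $\Q[\I_g]$. We extend the latter result to all of the groups above.

\begin{maintheorem}[Top homology]\label{main:top}
Let $g \geq 2$. Let $N$ be a normal subgroup of $\Mod_g$ such that $N \subset \K_g$ and $\I_g/N$ is amenable. Then $\HH_{2g-3}(N;\Q)$ is not finitely generated as a $\Q[\I_g]$-module. In particular, $\HH_{2g-3}(\I_g(k);\Q)$ is infinite-dimensional for all $k \geq 2$.
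\end{maintheorem}

\paragraph{Only three dimensions occur.}
Combined with classical results, Theorem \ref{main:amenable} shows that the three numbers in \eqref{eqn:known} account for every normal subgroup that contains a term of the Johnson filtration.

\begin{maintheorem}[Trichotomy]\label{main:trichotomy}
Let $g \geq 3$, and let $N$ be a normal subgroup of $\Mod_g$ that contains $\gamma_k(\I_g)$ for some $k$. Then one of the following holds.
\begin{enumerate}
\item The group $N$ has finite index in $\Mod_g$, and $\vcd(N) = 4g-5$.
\item The group $N$ is commensurable with $\I_g$, and $\vcd(N) = 3g-5$.
\item The group $N$ lies in $\K_g$, and $\cd(N) = 2g-3$.
\end{enumerate}
\end{maintheorem}

\paragraph{The difficulty.}
The group of mapping classes of a sphere that fix each of $2g$ punctures is built from $2g-3$ free groups by repeated use of the Birman exact sequence. Gluing the punctures in pairs relates it to $\Mod_g$. The part of it coming from $\I_g(k)$ is again an iterated extension of free groups, and one would like each of them to contribute $1$ to the dimension. However, these free groups are now infinitely generated, and cohomological dimension is not additive in such extensions. For instance, a free group of rank $2$ is an extension of $\Z$ by a free group.

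\paragraph{Homology as a module.}
We get around this by treating homology as a module. This resembles the point of view of Day--Putman \cite{DayPutman} on the Torelli subgroup $\IA_n$ of $\Aut(F_n)$. They showed that $\HH_2(\IA_n)$ becomes tractable when regarded as a module over the quotient $\GL_n(\Z)$. They reached it through the stabilizers for an action on a complex, which they analyzed inductively with a Birman exact sequence. We work in the top degree. Our quotients are amenable, so we can use a numerical invariant of modules, the rank.

\paragraph{Sketch of proof.}
Let $N$ be as in Theorem \ref{main:top}, and let $N_M$ be its stabilizer of a system $M$ of $g$ curves whose complement is a connected planar surface.

\begin{step}
We find additional symmetries of the homology of $N_M$.
\end{step}
\noindent
The group $N_M$ embeds as a normal subgroup of the pure mapping class group $P$ of the $2g$-punctured sphere. Although $\Mod_g/N$ is not amenable, $Q = P/N_M$ is.

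\begin{step}
We estimate the rank of the $Q$-module $\HH_{2g-3}(N_M;\C)$.
\end{step}
\noindent
This module is $\HH_{2g-3}(P;\C[Q])$, so it can be computed from the finitely generated free groups that make up $P$. A free group of rank $r$ multiplies the rank of the module by at least $r-1$. The final rank is thus at least $(2g-3)!$, which gives the lower bound on $\cd(N)$.

\begin{step}
We show that this homology survives in $N$.
\end{step}
\noindent
Here we use the action of $N$ on the complex of cycles from \cite{BBM}.

\begin{remark}
The second step has several relatives. Bianchi \cite{Bianchi} proved by other means that the commutator subgroup of the pure braid group on $n$ strands has dimension $n-2$. Gaboriau--No\^us \cite{GaboriauNous} used iterated extensions of free groups to find nonzero top-degree $\ell^2$-Betti numbers for $\Aut(F_n)$ and $\IA_n$. The principle that top-degree $\ell^2$-homology obstructs a drop in dimension on passing to a kernel appears in work of Fisher \cite{Fisher}. The use of amenability to compare $\ell^2$-homology with ordinary homology goes back to Cheeger--Gromov \cite{CheegerGromov}.
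\end{remark}

\paragraph{Outline.}
The results that we quote are collected in \S\ref{section:tools}, and the rank estimate is proved in \S\ref{section:estimate}. Theorems \ref{main:johnson} and \ref{main:amenable} are proved in \S\ref{section:dimension}, Theorem \ref{main:top} in \S\ref{section:top}, and Theorem \ref{main:trichotomy} in \S\ref{section:trichotomy}.

\section{Tools for the proof}\label{section:tools}

We need a rank function for modules (\S\ref{section:rank}), a description of the stabilizer of a cut system (\S\ref{section:cut}), and the complex of cycles (\S\ref{section:cycles}). The last of these is used only for Theorem \ref{main:top}.

\subsection{Ranks of modules over amenable groups}\label{section:rank}

Recall that abelian groups are amenable, and that amenability passes to subgroups, quotients, and extensions. Let $Q$ be an amenable group and let $\mathcal{N}(Q)$ be its group von Neumann algebra. The {\em rank} of a $\C[Q]$-module $V$ is
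\[\rk_Q(V) = \dim_{\mathcal{N}(Q)}\left(\mathcal{N}(Q) \otimes_{\C[Q]} V\right) \in [0,\infty],\]
where $\dim_{\mathcal{N}(Q)}$ is L\"uck's extension of the von Neumann dimension to arbitrary modules. For $Q = \Z^d$, this is the usual rank of a module over a ring of Laurent polynomials. We will use only the following properties.

\begin{theorem}[{\cite[Theorems 6.7, 6.29, and 6.37]{Luck}}]\label{theorem:rank}
Let $Q$ be an amenable group.
\begin{enumerate}
\item We have $\rk_Q(\C[Q]) = 1$.
\item The function $\rk_Q$ is additive on short exact sequences and on arbitrary direct sums.
\item If $Q_0$ is a subgroup of $Q$ and $V$ is a $\C[Q_0]$-module, then $\rk_Q(\Ind_{Q_0}^Q V) = \rk_{Q_0}(V)$.
\end{enumerate}
\end{theorem}

Amenability is what gives additivity on short exact sequences. It follows from additivity that rank cannot increase on passing to a submodule or a quotient. In particular, finitely generated modules have finite rank.

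\begin{lemma}\label{lemma:restrict}
Let $Q_0$ be a subgroup of an amenable group $Q$ and let $V$ be a $\C[Q]$-module. Then $\rk_{Q_0}(V) \geq \rk_Q(V)$.
\end{lemma}
\begin{proof}
The module $V$ is a quotient of $\Ind_{Q_0}^Q V$, whose rank is $\rk_{Q_0}(V)$.
\end{proof}

\subsection{Stabilizers of cut systems}\label{section:cut}

\begin{definition}
A group $P$ is {\em poly-free of type $(r_1,\ldots,r_m)$} if there are subgroups
\[1 = P_0 \lhd P_1 \lhd \cdots \lhd P_m = P\]
such that $P_i/P_{i-1}$ is free of finite rank $r_i \geq 1$ for each $i$.
\end{definition}

Let $\PMod_{0,n}$ be the group of mapping classes of an $n$-punctured sphere that fix each puncture. It is trivial for $n=3$. For $n \geq 4$, forgetting a puncture gives the Birman exact sequence \cite[\S 4.2]{FarbMargalit}
\[1 \longrightarrow F_{n-2} \longrightarrow \PMod_{0,n} \longrightarrow \PMod_{0,n-1} \longrightarrow 1.\]
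Its kernel is the fundamental group of a sphere with $n-1$ punctures. Induction on $n$ now gives the following.

\begin{lemma}\label{lemma:birman}
For $n \geq 4$, the group $\PMod_{0,n}$ is poly-free of type $(n-2,n-3,\ldots,2)$.
\end{lemma}

A {\em cut system} is a collection $M = \{c_1,\ldots,c_g\}$ of disjoint oriented simple closed curves on $\Sigma_g$ with connected complement. If there is a marked point, then the curves must avoid it. Let $S_M \subset \Mod_{g,p}$ be the subgroup that fixes the isotopy class of each oriented curve $c_i$. The complement of $M$ is a sphere with $2g$ punctures, and elements of $S_M$ preserve both sides of each $c_i$. Cutting along $M$ therefore gives an exact sequence
\begin{equation}\label{eqn:cut}
1 \longrightarrow Z_M \longrightarrow S_M \stackrel{\rho}{\longrightarrow} \PMod_{0,2g+p} \longrightarrow 1,
\end{equation}
where $Z_M$ is generated by the commuting Dehn twists $T_{c_1},\ldots,T_{c_g}$; see \cite[\S 3.6]{FarbMargalit}. Set $\I_M = S_M \cap \I_{g,p}$.

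\begin{lemma}\label{lemma:cut}
The map $\rho$ is injective on $\I_M$, and the group $S_M/\I_M$ is abelian.
\end{lemma}
\begin{proof}
Set $H = \HH_1(\Sigma_g;\Z)$. The classes $a_i = [c_i]$ extend to a symplectic basis $a_1,b_1,\ldots,a_g,b_g$ of $H$. The element $T_{c_1}^{n_1} \cdots T_{c_g}^{n_g}$ takes $b_i$ to $b_i \pm n_i a_i$, so it acts trivially on $H$ only if every $n_i$ is zero. Thus $Z_M \cap \I_M = 1$, which is the first assertion.

Let $L \subset H$ be the span of the $a_i$. An element $f \in S_M$ fixes $L$ pointwise. Since the intersection form identifies $H/L$ with the dual of $L$, it also acts trivially on $H/L$. The formula $f \mapsto f_{\ast} - \mathrm{id}$ thus defines a homomorphism from $S_M$ to the abelian group $\mathrm{Hom}(H/L,L)$. Its kernel is $\I_M$.
\end{proof}

\subsection{The complex of cycles}\label{section:cycles}

Fix a primitive class $x \in \HH_1(\Sigma_g;\Z)$. A {\em basic cycle} for $x$ is a formal sum $\sum n_i c_i$ of isotopy classes of disjoint oriented simple closed curves such that the $n_i$ are positive integers, the classes $[c_i]$ are linearly independent, and $\sum n_i [c_i] = x$. Bestvina--Bux--Margalit constructed a cell complex $\B_x$, the {\em complex of cycles}, whose vertices are the basic cycles for $x$. The natural action of $\I_g$ on the vertices extends to a cellular action on $\B_x$. Their upper bound on $\cd(\K_g)$ rests on the following theorem, which is all that we need to know about the higher cells.

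\begin{theorem}[{\cite[Theorem E and \S 6]{BBM}}]\label{theorem:cycles}
For $g \geq 2$, the complex $\B_x$ is contractible. For each cell $\sigma$ of $\B_x$, the stabilizer $(\K_g)_{\sigma}$ satisfies
\[\cd((\K_g)_{\sigma}) + \dim(\sigma) \leq 2g-3.\]
\end{theorem}

\section{The rank estimate}\label{section:estimate}

The goal of this section is the following proposition, which involves no surfaces.

\begin{proposition}\label{proposition:estimate}
Let $P$ be poly-free of type $(r_1,\ldots,r_m)$, and let $R$ be a normal subgroup of $P$ such that $Q = P/R$ is amenable. Then
\[\rk_Q(\HH_m(R;\C)) \geq (r_1-1)\cdots(r_m-1).\]
\end{proposition}

To prove this by induction, we keep $Q$ fixed and allow more general coefficients.

\begin{lemma}\label{lemma:estimate}
Let $P$ be poly-free of type $(r_1,\ldots,r_m)$ and let $Q$ be any amenable group. Let $V$ be a $\C[Q]$-module of finite rank on which $P$ acts by $\C[Q]$-linear maps. Then $\HH_j(P;V) = 0$ for $j>m$, and
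\[(r_1-1)\cdots(r_m-1) \rk_Q(V) \leq \rk_Q(\HH_m(P;V)) < \infty.\]
\end{lemma}
\begin{proof}
Assume first that $m=1$, so $P$ is free on elements $s_1,\ldots,s_r$ with $r=r_1$. Its homology vanishes above degree $1$, and there is an exact sequence of $\C[Q]$-modules
\[0 \longrightarrow \HH_1(P;V) \longrightarrow V^r \stackrel{\partial}{\longrightarrow} V, \qquad \partial(v_1,\ldots,v_r) = \sum_{i=1}^r (s_i-1)v_i.\]
The rank of the image of $\partial$ lies between $0$ and $\rk_Q(V)$. Since $\rk_Q(V)$ is finite, additivity gives
\[(r-1)\rk_Q(V) \leq \rk_Q(\HH_1(P;V)) \leq r \rk_Q(V).\]

Now assume that $m>1$. Let $P' = P_{m-1}$ and $F = P/P'$, so $F$ is free of rank $r_m$. The Hochschild--Serre spectral sequence
\[E^2_{i,j} = \HH_i(F;\HH_j(P';V)) \Longrightarrow \HH_{i+j}(P;V)\]
is natural in $V$, so it is a spectral sequence of $\C[Q]$-modules. We have $E^2_{i,j}=0$ for $i>1$ because $F$ is free, and for $j>m-1$ by induction. It follows that $\HH_j(P;V)=0$ for $j>m$ and that
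\[\HH_m(P;V) \cong \HH_1(F;W), \qquad \text{where } W = \HH_{m-1}(P';V).\]
The group $F$ acts on $W$ by $\C[Q]$-linear maps. By induction, the rank of $W$ is finite and at least $(r_1-1)\cdots(r_{m-1}-1)\rk_Q(V)$. The lemma follows by applying the case $m=1$ to $F$ and $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:estimate}]
Let $V = \C[Q]$, with $Q$ acting by left multiplication. Let $f \in P$ act on $V$ by right multiplication by the image of $f^{-1}$. These two actions commute, and $\rk_Q(V)=1$. Shapiro's lemma \cite[\S III.6 and \S III.8]{Brown} gives an isomorphism of $\C[Q]$-modules
\[\HH_m(P;V) \cong \HH_m(R;\C),\]
where the action on the right hand side is induced by conjugation. Now apply Lemma \ref{lemma:estimate}.
\end{proof}

\section{Calculating the dimension}\label{section:dimension}

We apply the rank estimate to stabilizers in \S\ref{section:stabilizer}. The dimension is then calculated for surfaces without boundary in \S\ref{section:closed} and for surfaces with boundary in \S\ref{section:boundary}.

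\subsection{The homology of a stabilizer}\label{section:stabilizer}

\begin{proposition}\label{proposition:stabilizer}
Let $g \geq 2$ and $p \in \{0,1\}$, and set $m = 2g-3+p$. Let $N$ be a normal subgroup of $\Mod_{g,p}$ such that $N \subset \I_{g,p}$ and $\I_{g,p}/N$ is amenable. For a cut system $M$, set $N_M = N \cap S_M$ and $Q_M = \I_M/N_M$. Then $Q_M$ is amenable, and
\[\rk_{Q_M}(\HH_m(N_M;\C)) \geq m!.\]
\end{proposition}
\begin{proof}
The group $Q_M$ embeds in $\I_{g,p}/N$, so it is amenable. Let $P = \PMod_{0,2g+p}$, let $\rho\colon S_M \rightarrow P$ be the surjection in \eqref{eqn:cut}, and let $R = \rho(N_M)$. Since $N_M$ is normal in $S_M$, the group $R$ is normal in $P$. Set $Q = P/R$.

\setcounter{claims}{0}
\begin{claims}
The group $Q$ is amenable.
\end{claims}
\begin{proof}[Proof of claim]
Consider the exact sequence
\[1 \longrightarrow Q_M \longrightarrow S_M/N_M \longrightarrow S_M/\I_M \longrightarrow 1.\]
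Its last term is abelian by Lemma \ref{lemma:cut}, so $S_M/N_M$ is amenable. The map $\rho$ induces a surjection from $S_M/N_M$ to $Q$.
\end{proof}

\begin{claims}\label{claim:rank}
We have $\rk_Q(\HH_m(R;\C)) \geq m!$.
\end{claims}
\begin{proof}[Proof of claim]
Since $2g+p = m+3$, Lemma \ref{lemma:birman} says that $P$ is poly-free of type $(m+1,m,\ldots,2)$. This list has $m$ entries, and Proposition \ref{proposition:estimate} gives the lower bound $m(m-1)\cdots 1$.
\end{proof}

By Lemma \ref{lemma:cut}, the map $\rho$ is injective on $\I_M$, which contains $N_M$. It therefore identifies $N_M$ with $R$ and identifies $Q_M$ with the subgroup $\rho(\I_M)/R$ of $Q$. These identifications respect the conjugation actions on homology. Lemma \ref{lemma:restrict} and Claim \ref{claim:rank} now give
\[\rk_{Q_M}(\HH_m(N_M;\C)) \geq \rk_Q(\HH_m(R;\C)) \geq m!. \qedhere\]
\end{proof}

\subsection{Surfaces without boundary}\label{section:closed}

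\begin{proof}[Proof of Theorem \ref{main:amenable}]
Choose a cut system $M$. By Proposition \ref{proposition:stabilizer}, the subgroup $N_M$ of $N$ has nonzero homology in degree $2g-3+p$. Hence
\[\cd(N) \geq \cd(N_M) \geq 2g-3+p.\]

For the reverse inequality, it suffices to show that $\cd(\K_{g,p}) \leq 2g-3+p$. When $p=0$, this is the theorem of Bestvina--Bux--Margalit in \eqref{eqn:known}. When $p=1$, forgetting the marked point maps $\K_{g,1}$ to $\K_g$. By the Birman exact sequence, the kernel of this map is the group $\Lambda$ of elements of $\pi$ whose images in $\pi/\gamma_3(\pi)$ are central. As $g \geq 2$, the group $\pi$ surjects onto a free group of rank $2$, so $\pi/\gamma_3(\pi)$ surjects onto the integer Heisenberg group. The center of the Heisenberg group has infinite index, so $\Lambda$ has infinite index in $\pi$ and is therefore free. We conclude that
\[\cd(\K_{g,1}) \leq \cd(\Lambda) + \cd(\K_g) \leq 2g-2. \qedhere\]
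\end{proof}

\begin{proof}[Proof of Theorem \ref{main:johnson}]
For $k \geq 2$, the group $\I_g(k)$ is normal in $\Mod_g$ and lies in $\K_g$. The quotient $\I_g/\I_g(k)$ is nilpotent, so Theorem \ref{main:amenable} applies.
\end{proof}

\subsection{Surfaces with boundary}\label{section:boundary}

Let $\Mod_g^1$ be the mapping class group of a genus $g$ surface with one boundary component. Its Johnson filtration $\I_g^1(k)$ is defined by its action on the free fundamental group $F$ of this surface, with basepoint on the boundary.

\begin{proposition}
For $g \geq 2$ and $k \geq 3$, we have $\cd(\I_g^1(k)) = 2g-2$.
\end{proposition}
\begin{proof}
Capping the boundary with a marked disc gives a surjection $\Mod_g^1 \rightarrow \Mod_{g,1}$ whose kernel is generated by the boundary twist $T_{\partial}$. For $n \neq 0$, the element $T_{\partial}^n$ acts on $F$ as conjugation by a nonzero power of the boundary loop, and this power does not lie in $\gamma_3(F)$. The center of $F/\gamma_4(F)$ is $\gamma_3(F)/\gamma_4(F)$, so $T_{\partial}^n \notin \I_g^1(3)$.

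It follows that $\I_g^1(k)$ maps isomorphically onto a normal subgroup $N$ of $\Mod_{g,1}$, and clearly $N \subset \K_{g,1}$. The group $\I_{g,1}/N$ is a quotient of the nilpotent group $\I_g^1(1)/\I_g^1(k)$. Theorem \ref{main:amenable} thus gives $\cd(N) = 2g-2$.
\end{proof}

\section{The top homology group}\label{section:top}

So far we have found homology in a subgroup of $N$. We now show that it injects into the homology of $N$, and that different cut systems contribute independently.

\begin{proof}[Proof of Theorem \ref{main:top}]
Set $m = 2g-3$ and $\Delta = \I_g/N$. The action of $\I_g$ on the homology of $N$ factors through the amenable group $\Delta$. If $\HH_m(N;\Q)$ were finitely generated over $\Q[\I_g]$, then $\HH_m(N;\C)$ would be finitely generated over $\C[\Delta]$. It is therefore enough to prove that
\begin{equation}\label{eqn:infinite}
\rk_{\Delta}(\HH_m(N;\C)) = \infty.
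\end{equation}
Fix a primitive class $x \in \HH_1(\Sigma_g;\Z)$. Let $\mathcal{V}$ be a set of representatives for the $\I_g$-orbits of vertices of $\B_x$. For $v \in \mathcal{V}$, let $N_v$ be the stabilizer of $v$ in $N$, and let $\Delta_v = (\I_g)_v/N_v \subset \Delta$.

\setcounter{claims}{0}
\begin{claims}\label{claim:inject}
There is an injection of $\C[\Delta]$-modules
\[\bigoplus_{v \in \mathcal{V}} \Ind_{\Delta_v}^{\Delta} \HH_m(N_v;\C) \longrightarrow \HH_m(N;\C).\]
\end{claims}
\begin{proof}[Proof of claim]
Let $C_{\ast}$ be the cellular chain complex of $\B_x$ with coefficients in $\C$. Since $\B_x$ is contractible, there is a spectral sequence \cite[\S VII.7]{Brown}
\[E^1_{i,j} = \HH_j(N;C_i) \Longrightarrow \HH_{i+j}(N;\C).\]
As $C_{\ast}$ is a complex of $\I_g$-modules, this is a spectral sequence of $\C[\Delta]$-modules. By Shapiro's lemma, $E^1_{i,j}$ is a direct sum of groups $\HH_j(N_{\sigma};\C_{\sigma})$, where $\sigma$ is an $i$-cell and $\C_{\sigma}$ is its orientation module. We have $N_{\sigma} \subset (\K_g)_{\sigma}$, so Theorem \ref{theorem:cycles} implies that $E^1_{i,j} = 0$ for $i+j>m$.

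Every differential into position $(0,m)$ starts in total degree $m+1$, and every differential out of it ends in a negative column. All of them therefore vanish, so $E^1_{0,m} = E^{\infty}_{0,m}$ is a submodule of $\HH_m(N;\C)$. Finally, $C_0$ is the sum of the permutation modules $\C[\I_g/(\I_g)_v]$ for $v \in \mathcal{V}$. This identifies $E^1_{0,m}$ with the direct sum in the claim.
\end{proof}

\begin{claims}\label{claim:many}
Infinitely many $v \in \mathcal{V}$ are supported on cut systems.
\end{claims}
\begin{proof}[Proof of claim]
Let $\{c_1,\ldots,c_g\}$ be a cut system. For $n \geq 1$, consider
\[z_n = c_1 + \cdots + c_{g-1} + n c_g.\]
Since $g \geq 2$, the homology class of $z_n$ is primitive. The group $\Mod_g$ acts transitively on primitive classes, so some mapping class takes $z_n$ to a basic cycle for $x$. The largest coefficient of this basic cycle is $n$. Different values of $n$ thus give different $\I_g$-orbits of vertices.
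\end{proof}

Let $v$ be supported on a cut system $M$. The curves in $M$ have distinct homology classes, so an element of $\I_g$ that fixes $v$ fixes each of these oriented curves. Hence $(\I_g)_v = \I_M$, $N_v = N_M$, and $\Delta_v = Q_M$. By Theorem \ref{theorem:rank} and Proposition \ref{proposition:stabilizer},
\[\rk_{\Delta}\left(\Ind_{\Delta_v}^{\Delta} \HH_m(N_v;\C)\right) = \rk_{Q_M}(\HH_m(N_M;\C)) \geq m!.\]
Claims \ref{claim:inject} and \ref{claim:many} show that $\HH_m(N;\C)$ contains a direct sum of infinitely many modules of rank at least $1$. This proves \eqref{eqn:infinite}.
\end{proof}

\section{The trichotomy}\label{section:trichotomy}

We close by proving Theorem \ref{main:trichotomy}. Let $g \geq 3$, and set $H = \HH_1(\Sigma_g;\Z)$ and $A = \I_g/\K_g$. We will use three classical facts.
\begin{itemize}
\item The group $A$ is free abelian, and as an $\Sp_{2g}(\Z)$-module it is $(\bigwedge^3 H)/H$; see \cite{JohnsonAbelian}. In particular, $A \otimes \Q$ is irreducible. The action is also faithful, since it comes from a nontrivial representation of the algebraic group $\Sp_{2g}$ in which $-\mathrm{id}$ acts as $-1$.
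\item The group $\I_g$ is finitely generated, and $\HH_1(\I_g;\Q) \rightarrow A \otimes \Q$ is an isomorphism \cite{JohnsonI,JohnsonIII}.
\item Every normal subgroup of $\Sp_{2g}(\Z)$ either has finite index or lies in $\{\pm \mathrm{id}\}$; see \cite{Mennicke}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main:trichotomy}]
Set $N_0 = N \cap \I_g$. By hypothesis, $\I_g/N_0$ is nilpotent. The image of $N_0$ in $A$ is an $\Sp_{2g}(\Z)$-submodule, so either it has finite index or it is zero.

Suppose that it has finite index. The finitely generated nilpotent group $\I_g/N_0$ then has finite abelianization, so it is finite. The group $N/N_0$ is a normal subgroup of $\Sp_{2g}(\Z)$. If it has finite index, then $N$ has finite index in $\Mod_g$. Otherwise it has order at most $2$, and $N$ is commensurable with $\I_g$. In both cases, $\vcd(N)$ is given by \eqref{eqn:known}.

Suppose instead that the image of $N_0$ in $A$ is zero. Then $[N,\I_g] \subset N_0 \subset \K_g$, so $N$ acts trivially on $A$. By faithfulness, $N$ lies in $\I_g$, and thus $N = N_0 \subset \K_g$. Theorem \ref{main:amenable} now shows that $\cd(N) = 2g-3$.
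\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{BBM}
M. Bestvina, K.-U. Bux, and D. Margalit, The dimension of the Torelli group, J. Amer. Math. Soc. 23 (2010), 61--105.

\bibitem{Bianchi}
A. Bianchi, On the homology of the commutator subgroup of the pure braid group, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{Brown}
K. S. Brown, {\it Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{CheegerGromov}
J. Cheeger and M. Gromov, $L_2$-cohomology and group cohomology, Topology 25 (1986), 189--215.

\bibitem{DGO}
F. Dahmani, V. Guirardel, and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{DayPutman}
M. Day and A. Putman, On the second homology group of the Torelli subgroup of $\Aut(F_n)$, Geom. Topol. 21 (2017), 2851--2896.

\bibitem{Farb}
B. Farb, Some problems on mapping class groups and moduli space, in {\it Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006, 11--55.

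\bibitem{FarbMargalit}
B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Fisher}
S. P. Fisher, On the cohomological dimension of kernels of maps to $\Z$, preprint, 2024.

\bibitem{GaboriauNous}
D. Gaboriau and C. No\^us, On the top-dimensional $\ell^2$-Betti numbers, Ann. Fac. Sci. Toulouse Math. 30 (2021).

\bibitem{GaifullinTop}
A. A. Gaifullin, On the top homology group of the Johnson kernel, Mosc. Math. J. 22 (2022).

\bibitem{GaifullinStable}
A. A. Gaifullin, Finite generation, algebraicity, and representation stability for homology of Torelli groups, preprint, 2026, arXiv:2606.13517.

\bibitem{Harer}
J. L. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, Invent. Math. 84 (1986), 157--176.

\bibitem{JohnsonAbelian}
D. Johnson, An abelian quotient of the mapping class group $\I_g$, Math. Ann. 249 (1980), 225--242.

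\bibitem{JohnsonI}
D. Johnson, The structure of the Torelli group I: A finite set of generators for $\I$, Ann. of Math. 118 (1983), 423--442.

\bibitem{JohnsonII}
D. Johnson, The structure of the Torelli group II: A characterization of the group generated by twists on bounding curves, Topology 24 (1985), 113--126.

\bibitem{JohnsonIII}
D. Johnson, The structure of the Torelli group III: The abelianization of $\I$, Topology 24 (1985), 127--144.

\bibitem{Luck}
W. L\"uck, {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Mennicke}
J. Mennicke, Zur Theorie der Siegelschen Modulgruppe, Math. Ann. 159 (1965), 115--129.

\end{thebibliography}

\end{document}
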